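\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theoremi}{Theorem}
\newtheorem{corollaryi}[theoremi]{Corollary}
\newtheorem{remarki}[theoremi]{Remark}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\renewcommand*{\d}{\mathop{}\!\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ob}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\Cas}{\mathsf C}
\newcommand{\tO}{\widetilde O}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}

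\title[The Yang--Mills--Higgs field in the plane]{The non-abelian Yang--Mills--Higgs field in the plane: thermodynamic limit, Euclidean invariance and mass gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct the Yang--Mills--Higgs field on the whole plane, for any compact connected group and a sufficiently heavy Higgs field, and we prove that it satisfies the Osterwalder--Schrader axioms with a mass gap. For arbitrary couplings, we obtain moment bounds which are uniform in the mesh and in the volume.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{From magnetic impurities to the Higgs field}
A charged particle which runs along a planar loop $X$ in a magnetic field $B$ acquires the phase $\exp(i\int\mathbf n_XB)$, where $\mathbf n_X$ is the winding function of $X$. Suppose that $X$ is Brownian, with duration $T$, and that $B$ is a dense Poisson cloud of small fluxes. Sauzedde \cite{S1} proved that the average of this phase over the cloud contains a damping factor: the large windings near the path give the particle a mass. When the fluxes are centred and scaled so that $B$ becomes a white noise, the damping factor is $\exp(-\frac12\int\mathbf n_X^2)$. At resolution $\eps$, this integral diverges like $\frac T{2\pi}\log\frac1\eps$ \cite{Werner,S2}. Once the infinite mass is subtracted, a gas of such loops is Symanzik's representation of the abelian Yang--Mills--Higgs field. The construction of this field and of its non-abelian version is the motivation given in \cite{S2} for the study of these windings. We construct the non-abelian field here, as a quantum field theory on the whole plane.

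Let $G$ be a compact connected Lie group with a bi-invariant metric, whose normalisation plays the role of the gauge coupling. Let $q_t$ be the density, with respect to the Haar probability measure, of the Brownian motion on $G$ generated by half the Laplacian. Let $G$ act orthogonally on a Euclidean space $V$ of dimension $d_V\ge1$, and let $\Cas=-\sum_iT_i^2$ be the Casimir operator on $V$, where $(T_i)$ is an orthonormal basis of the Lie algebra. It is non-negative and commutes with $G$. Let $P$ be a $G$-invariant polynomial on $V$, of degree at least $4$, whose leading homogeneous part is positive away from $0$.

A \emph{lattice} with mesh $\eps$ is the image $\Lambda$ of $\eps\Z^2$ by any isometry of the plane. For $L\in\eps\mathbb N$, we wrap $\Lambda$ along its own axes on a square torus of side $L$. A configuration consists of elements $U_{xy}=U_{yx}^{-1}\in G$ on the edges and $\phi_x\in V$ on the vertices. We consider the probability measure
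\begin{equation}\label{eq:model}
\d\mu_{\Lambda,L}\propto e^{-S(U,\phi)}\prod_{\text{plaquettes }p}q_{\eps^2}(U_{\partial p})\d U\d\phi,
\end{equation}
\[
S=\frac12\sum_{\{x,y\}}|U_{xy}\phi_y-\phi_x|^2+\eps^2\sum_x\Big(\frac12\langle\phi_x,(m^2-c_\eps)\phi_x\rangle+\wick P(\phi_x)\Big),\qquad c_\eps=\frac{\Cas}{2\pi}\log\frac1\eps .
\]
Here $\wick Q=\exp(-\frac12g_\eps(m^2)\Delta_V)Q$, where $\Delta_V$ is the usual Laplacian of $V$ and $g_\eps(m^2)$ is the variance at one site of the scalar free field with mass $m$ on $\eps\Z^2$. The counterterm $c_\eps$ is the mass created by the windings.

We use two kinds of \emph{observables}. The first are the local fields
\[
\Ob_Q(f)=\int f(x)\,\wick Q(\phi(x))\d x,
\]
where $Q$ is a $G$-invariant polynomial, $f\in L^{3/2}(\R^2)$ has compact support, and $\phi(x)$ is the value at the nearest vertex. The second are the Wilson loops, that is, continuous class functions of the holonomy along a polygonal loop. On the lattice, we move the corners of the loop to nearest vertices and join them by staircases (see Section~\ref{sec:not}).

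\subsection{The field in the whole plane}
Our first result is a mass gap which is uniform in both cut-offs. Let $[X]$ be the number of unit discs needed to cover a set $X$.

\begin{theoremi}\label{th:gap}
For all $G,V,P$, there exist $m_0,\eps_0,\gamma,C>0$ with the following property. If $m\ge m_0$, $\eps\le\eps_0$, $L\ge C$, and if $F,F'$ are bounded measurable functions of the configuration in $X$ and $X'$ respectively, then
\[
|\Cov_{\mu_{\Lambda,L}}(F,F')|\le e^{C([X]+[X'])}\|F\|_\infty\|F'\|_\infty\,e^{-\gamma d(X,X')}.
\]
\end{theoremi}

Let $\|f\|_*$ be the sum of the $L^{3/2}$ norms of $f$ on the unit squares centred on $\Z^2$.

\begin{theoremi}\label{th:limit}
Let $m\ge m_0$. As $\eps\to0$ and $L\to\infty$, in any way, every finite family of observables converges in distribution, together with all its joint moments. The limit $\mu$ does not depend on the positions and orientations of the lattices, and has the following properties.
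\begin{enumerate}[(i)]
\item It is invariant under all isometries of the plane, and it is reflection positive.
\item For each $Q$ there exists $C$ such that, for all $k\ge1$ and all $f$,
\begin{equation}\label{eq:moments}
\|\Ob_Q(f)\|_{L^k(\mu)}\le Ck^C\|f\|_* .
\end{equation}
\item If $F,F'$ are polynomials in the observables, the covariance between $F$ and the translate of $F'$ by $x$ is $O(e^{-\gamma|x|})$.
\item The truncated two-point function of $\wick{|\phi|^2}$ does not vanish identically away from the diagonal. The joint law of finitely many Wilson loops is absolutely continuous with respect to their law under the pure Yang--Mills measure.
\end{enumerate}
\end{theoremi}

\begin{corollaryi}\label{co:W}
For $m\ge m_0$, the moments of any finite family of fields $\Ob_Q$ which contains $\wick{|\phi|^2}$ are the Schwinger functions of a Wightman theory in dimension $1+1$. Its vacuum is unique, its Hamiltonian is non-zero, and the spectrum of this Hamiltonian is contained in $\{0\}\cup[\gamma,\infty)$.
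\end{corollaryi}

By scaling, the condition $m\ge m_0$ means that the couplings are weak compared to the mass. Without it, we still control the large volume behaviour.

\begin{theoremi}\label{th:all}
There exists $m_1$, which does not depend on $P$, such that for $m\ge m_1$ the bound \eqref{eq:moments} holds under $\mu_{2^{-n}\Z^2,L}$, uniformly over large $n$ and large even integers $L$. Hence the moments of the local fields converge along subsequences as $n,L\to\infty$. Each limit satisfies \eqref{eq:moments}, is translation invariant, and is reflection positive with respect to both axes.
\end{theoremi}

As $P$ may contain any negative multiple of $|\phi|^2$, Theorem~\ref{th:all} covers all couplings, including deep sombrero potentials.

For $G=U(1)$, the continuum and infinite volume limits are due to Brydges, Fr\"ohlich and Seiler \cite{BFS} and to King \cite{King}; see also \cite{CC,BCCKM}. For non-abelian groups, the closest result is the recent solution of the ultraviolet problem by Bringmann, Cao, Hairer and Zhao \cite{BCHZ}, who construct the Yang--Mills--Higgs measure by stochastic quantisation. Exponential clustering at a fixed mesh goes back to \cite{OSe}, a Gaussian scaling limit of the $SU(2)$ model is obtained in \cite{Chatterjee}, and a tightness result with fermionic matter in \cite{KK}. Holonomies along Brownian paths and the Laplacian in a white noise magnetic field are studied in \cite{AK,S3,MM}. To our knowledge, the thermodynamic limit, the Euclidean invariance and the mass gap were open for every non-abelian continuum Yang--Mills--Higgs model. Corollary~\ref{co:W} is the gauge-theoretic counterpart of the theorem of Glimm, Jaffe and Spencer \cite{GJS} on weakly coupled $P(\phi)_2$ models.

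The main obstacle is that $c_\eps$ is a negative mass. The quadratic part of $S$ is positive only because the gauge field is rough, and in a large volume there are regions where it is not positive. We add to it a random mass which depends locally on $U$, and we subtract the same mass from the potential. We then write $\phi=T\zeta$, where $T$ is a \emph{polynomial} in the covariant Laplacian which approximates the square root of the covariance. In the variables $(U,\zeta)$, the model is a small perturbation of a field with finite range of dependence, and all the unbounded terms in the perturbation have finite range. A single Mayer expansion then suffices.

This requires ultraviolet estimates which are local, uniform in $m$, and insensitive to the orientation of the lattice. We prove them in Section~\ref{sec:uv}, and we do not use \cite{BCHZ}. We borrow the dyadic construction of a good gauge from Chevyrev \cite{Chevyrev}, the forward-backward martingale decomposition from \cite{LZ,NPSS}, the use of polynomials to obtain finite range from Bauerschmidt \cite{Bauerschmidt}, and the integrability argument from Nelson \cite{Nelson}.

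\begin{remarki}
We do not identify the value of the gap, nor do we study scattering. In Theorem~\ref{th:all}, we claim neither uniqueness nor rotation invariance of the limits.
\end{remarki}

\section{Notations}\label{sec:not}
\subsection{Lattices and operators}
We write $\Lambda=x_0+\eps(\Z e_1+\Z e_2)$, with $(e_1,e_2)$ a positively oriented orthonormal basis. We say that $\Lambda$ has \emph{order} $n$ if $2^{-n}\le\eps\le2^{1-n}$. The \emph{tile} of a vertex is the square of side $\eps$ centred on it. A function on $\Lambda$ is identified with a function which is constant on tiles, and $\Pi$ is the orthogonal projection of $L^2(\R^2,V)$ on these lattice fields. Potentials and smooth cut-offs are sampled at the vertices, whereas an indicator function $\one_a$ acts on $L^2$ by plain multiplication.

Functions of a lattice operator are extended by $0$ on the orthogonal complement of the space on which it acts, and kernels are taken with respect to the Lebesgue measure. We write $\|\cdot\|$ for $L^2$ and operator norms, $\|\cdot\|_{\rm tr}$ for the trace norm, $\Tr$ for the trace, and $\tr$ for the trace on $V$. We set
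\[
\nabla_jw(x)=\frac{w(x+\eps e_j)-w(x)}\eps,\qquad D_jw(x)=\frac{U_{x,x+\eps e_j}w(x+\eps e_j)-w(x)}\eps,
\]
and $\Delta_0=\sum_j\nabla_j^*\nabla_j$, $\Delta=\sum_jD_j^*D_j$. Thus $g_\eps(\nu)=(\Delta_0+\nu)^{-1}(x,x)$. A pair such as $(\nabla_1w,\nabla_2w)$ is identified with $\nabla w=\sum_j\nabla_jw\otimes e_j$, so that it can be compared with its analogue on another lattice. Ordinary derivatives are written $\partial$. The constants $C,c>0$ never depend on the lattice or on the volume.

\subsection{Holonomies}
The holonomy of a polygonal path $(x_0,\dots,x_k)$ is $U_{x_0x_1}\cdots U_{x_{k-1}x_k}$. A gauge transformation $h$ replaces $U_{xy}$ with $h_xU_{xy}h_y^{-1}$ and $\phi_x$ with $h_x\phi_x$. The \emph{radial gauge} at a point $o$ is given by $h_x=U_{ox}$. In sums, elements of $G$ and of its Lie algebra stand for their action on $V$. A \emph{staircase} is a lattice path whose two coordinates are monotone and which stays within distance $2\eps$ of its chord.

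\section{Former results}
\begin{lemma}[\cite{Driver,Levy,Levy2}]\label{le:YM}
On a finite connected polygonal graph in the plane, $\prod_fq_{|f|}(U_{\partial f})\d U$, where $f$ ranges over the bounded faces, is a probability measure. These measures are consistent under refinement: integration over the edges which subdivide a face $f$ gives back $q_{|f|}(U_{\partial f})$. After normalisation, the same holds on a torus, for graphs whose faces are discs. In the plane, if the edges of a spanning tree are gauged to $1$, the variables $U_{\partial f}$ are independent with densities $q_{|f|}$.
\end{lemma}

We write $\PP$ for the resulting law of the holonomies of all the segments in the plane. Recall that $q_t>0$, that $q_t(g)=q_t(g^{-1})$, that $q_t\to1$ uniformly as $t\to\infty$, and that $d(g,1)>K\sqrt t$ has probability at most $Ce^{-cK^2}$ under $q_t$.

\begin{corollary}\label{co:YM}
Under $\PP$, gauge-invariant functions of the edges in pairwise disjoint lattice squares are independent. The loop formed by a staircase of length $l$ and its chord has the holonomy of a Brownian motion at some time $t\le4\eps l$.
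\end{corollary}
\begin{proof}
For the first claim, use a spanning tree which contains a spanning tree of each square. For the second, use one which contains the chord. The holonomy of the loop is then the product of the holonomies, or their inverses, of the successive faces between the two paths.
\end{proof}

\begin{lemma}[{\cite[Theorem 4.4.4]{LL}}]\label{le:pot}
There exist a function $\mathfrak a$ on $\Z^2$ and a constant $\mathfrak k$ such that $\mathfrak a(0)=0$, $\frac14\sum_{y\sim x}\mathfrak a(y)-\mathfrak a(x)=\one_{x=0}$, and $\mathfrak a(x)=\frac2\pi\log|x|+\mathfrak k+O(|x|^{-2})$.
\end{lemma}

\begin{lemma}[{\cite[Chapters 5 and 6]{Janson}}]\label{le:hyper}
If $Z$ belongs to the sum of the Wiener chaoses of order at most $j$, then $\|Z\|_p\le p^{j/2}\|Z\|_2$ for $p\ge2$, and $|Z|>t\|Z\|_2$ has probability at most $C_j\exp(-c_jt^{2/j})$.
\end{lemma}

\begin{lemma}[\cite{AP}]\label{le:AP}
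Let $0<\alpha<1$. For $F$ an $\alpha$-H\"older function on $[0,1]$ and self-adjoint operators $0\le R,R'\le1$, we have $\|F(R)-F(R')\|\le C_\alpha|F|_{\mathcal C^\alpha}\|R-R'\|^\alpha$.
\end{lemma}

In the next lemma, a torus is cut into finitely many closed cells. A \emph{polymer} $Y$ is a connected union of cells, and $\#Y$ is their number. A \emph{cluster} is a set of polymers whose union is connected, and its size $\#\mathcal C$ is the sum of their sizes.

\begin{lemma}[\cite{KP}]\label{le:KP}
Let $w$ be weights such that $\sum_{Y\cap a\ne\emptyset}|w(Y)|e^{11\#Y}\le1$ for every cell $a$. Let $Z(X)$ be the sum of $\prod w(Y)$ over the sets of pairwise disjoint polymers which avoid $X$. Then
\[
\frac{Z(X)}{Z(\emptyset)}=\exp\Big(-\sum_{\mathcal C\text{ meets }X}w^T(\mathcal C)\Big),\qquad\sum_{\mathcal C\text{ meets }a}|w^T(\mathcal C)|e^{10\#\mathcal C}\le1,
\]
where $w^T(\mathcal C)$ is a continuous function of the weights of the polymers in $\mathcal C$.
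\end{lemma}

\begin{lemma}[Chessboard estimate, \cite{FILS}]\label{le:chess}
Cut a torus of even integer side $L$ into unit squares. Let $\langle\cdot\rangle$ be a state which is reflection positive with respect to each pair of opposite lines of this grid. If $F\ge0$ depends on one closed square, and $F_a$ is its image in the square $a$ by successive reflections, then $\langle F\rangle\le\langle\prod_aF_a\rangle^{1/L^2}$.
\end{lemma}

\begin{lemma}[\cite{OS}]\label{le:OS}
Normalised Schwinger functions of scalar fields which are symmetric, Euclidean invariant, reflection positive and clustering, and which satisfy $|S_k(f_1\otimes\dots\otimes f_k)|\le C^k(k!)^C\prod|f_i|$ for a fixed Schwartz norm, are those of a Wightman theory with a unique vacuum.
\end{lemma}

\section{Comparison of two lattices}\label{sec:uv}
In this section we work in the plane, under $\PP$. We fix a Borel set $a$ in the closed unit disc, on which the constants do not depend.

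\subsection{The local operator}
Set $c_1=1+\|\Cas\|$ and $B=B(0,6)$. A function $M\ge0$ on $B(0,7)$ is \emph{admissible at order $n$} if its supremum and its Lipschitz constant are at most $300c_1n$. For such an $M$ and a lattice of order $n$, let
\[
H=\Delta-c_\eps+M+\cV,\qquad\cV(x)=\min\big(\eps^{-1},((6-|x|)^{-4}-1)_+\big),
\]
with Dirichlet condition outside $B$. Let $\lambda_1(H)$ be its smallest eigenvalue. When $H\ge0$ and $\nu\ge1$, we set $R_\nu=(H+\nu)^{-1}$ and
\[
\sigma_\nu(x)=R_\nu(x,x)-g_\eps(\nu),\qquad
\cD_\nu=\Tr[\one_a\log(H+\nu)]-d_V\int_a\big(\log(\Delta_0+\nu)(x,x)+g_\eps(\nu)M(x)\big)\d x .
\]

\begin{lemma}\label{le:det}
For every $U$ such that $H\ge0$ and every $\nu\geq1$, we have $|R_\nu(x,y)|\le Cn^2$, $\Tr R_\nu\le Cn^2$ and $-Cn^2\le\cD_\nu\le Cn^24^n$. For fixed $n$, $\cD_\nu\to0$ as $\nu\to\infty$, uniformly in all the other data. Moreover, $\Tr(\Delta+\cV+1)^{-2}\le C$.
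\end{lemma}
\begin{proof}
The resolvent of $\Delta+\cV$ is given by a sum over lattice paths in $B$,
\begin{equation}\label{eq:walk}
\widetilde R_\nu(x,y)=\sum_{\pi:x\to y}U_\pi\prod_{i=0}^{|\pi|}\big(4+\eps^2\nu+\eps^2\cV(\pi_i)\big)^{-1}.
\end{equation}
Its norm is thus at most $R^0_\nu(x,y)=(\Delta_0+\nu)^{-1}(x,y)$. By Fourier transform, $R_\nu^0\le g_\eps(\nu)\le Cn$ and
\begin{equation}\label{eq:free}
\int R^0_\nu(x,y)^2\d y\le\frac C\nu,\qquad\eps^2\sum_y|x-y|R_\nu^0(x,y)^2\le\frac C{\nu^{3/2}},\qquad\Big|\partial_\nu g_\eps(\nu)+\frac1{4\pi\nu}\Big|\le Cn\eps^2 .
\end{equation}
This gives the last claim. With $Y=M-c_\eps$, we have $R_\nu=\widetilde R_\nu-\widetilde R_\nu Y\widetilde R_\nu+\widetilde R_\nu YR_\nu Y\widetilde R_\nu$. The kernels of the last two terms are bounded by $Cn/\nu$ and $Cn^2/\nu^2$, which gives the bounds on $R_\nu$.

Since $M$ is Lipschitz and $c_\eps$ commutes with $G$, $(\widetilde R_sY\widetilde R_s)(x,x)=Y(x)\widetilde R_s^2(x,x)+O(ns^{-3/2})$. We integrate over $s\ge\nu$, and use that the difference of two logarithms is the integral of the opposite difference of the resolvents. With $\Theta_\nu(x)=g_\eps(\nu)-\widetilde R_\nu(x,x)$, we obtain
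\begin{align}
\sigma_\nu&=-\Theta_\nu+O(n^2/\nu),\label{eq:sigma}\\
\cD_\nu&=\int_\nu^\infty\!\!\int_a\tr\Theta_s(x)\d x\d s-\int_a\tr(Y\Theta_\nu)-|a|g_\eps(\nu)\tr c_\eps+O(n^2\nu^{-1/2}).\label{eq:D}
\end{align}
Put $z_s=(1+\eps^2s/4)^{-1}$. On $a$, \eqref{eq:walk} shows that $0\le\Theta_s\le2g_\eps(s)$ and that $\Theta_s\le\sum_{k\ge1}z_s^{k+1}=4z_s/(\eps^2s)$. The claims on $\cD_\nu$ follow.
\end{proof}

Let now $\Lambda,\Lambda'$ be any two lattices of order $n$. Primes refer to $\Lambda'$. We call a gauge \emph{tame} if $d(U_{xx'},1)\le2^{-n/3}$ whenever $x\in\Lambda$ and $x'\in\Lambda'$ lie in $B(0,7)$ and have overlapping tiles.

\begin{proposition}\label{pr:comp}
There exists $\kappa>0$ such that the following holds for $n$ large. There are deterministic numbers $\omega_\nu$ with $|\omega_\nu|\le Cn^C$, and a gauge-invariant event $\mathcal G$ which depends on finitely many segments in $B(0,7)$, with $\PP(\mathcal G^c)\le C_re^{-n^r}$ for every $r$. On $\mathcal G$, the radial gauge at $0$ is tame. In every tame gauge and for every admissible $M$,
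\begin{equation}\label{eq:bottom}
\lambda_1(H')\ge\min(\lambda_1(H),n)-2^{-\kappa n}
\end{equation}
on $\mathcal G$, and if moreover $H,H'\ge0$, then for all $\nu\ge1$,
\begin{equation}\label{eq:comp}
\|R_\nu-R_\nu'\|+\|\sigma_\nu-\sigma_\nu'\|_{L^1(a)}+|\cD_\nu'-\cD_\nu-\omega_\nu|\le2^{-\kappa n}.
\end{equation}
\end{proposition}

\subsection{Strategy for the comparison}
Fix an integer $r\ge1$ and let $K=n^r$. In the rest of this section, $n$ is large depending on $r$. We write $x\lesssim y$ or $x=\tO(y)$ if $|x|\le Cn^Cy$, where $C$ may depend on $r$. An event is \emph{negligible} if its probability is at most $C2^{Cn}e^{-cK^2}$. All the negligible events below are gauge invariant and depend on finitely many segments in $B(0,7)$. Set
\[
\eta=2^{-n/12},\qquad\tau=\eta^{1/10},\qquad\nu_*=\tau^{-1/4},\qquad k_*=\lfloor\eps^{-2}\nu_*^{-1/2}\rfloor .
\]
The proposition follows from three lemmas. The first one provides gauges in which the connection is bounded by a power of $n$. The second one extracts the counterterm, and the third one controls the small loops.

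\begin{lemma}\label{le:gauge}
There exists $\varrho$ with $1/\varrho\lesssim1$ such that the following holds outside a negligible event. The radial gauge at $0$ is tame. Each disc of radius $\varrho$ centred in $B$ has a gauge in which $d(U_{xy},1)\lesssim\eps$ for all $x,y\in\Lambda\cup\Lambda'$ in the disc with $|x-y|\le2^{4-n}$.
\end{lemma}

\begin{lemma}\label{le:forms}
Outside a negligible event, the following holds in every tame gauge. Let $u$ and $v$ be fields on $\Lambda$ and $\Lambda'$, supported in $B$, with $\|u\|+\|\Delta u\|\le1$ and $\|v\|+\|\Delta'v\|\le1$. Then
\[
\big|\langle u,(\Delta'-c_{\eps'})v\rangle-\langle(\Delta-c_\eps)u,v\rangle\big|+\|u-\Pi'u\|+\|v-\Pi v\|\lesssim\eta .
\]
\end{lemma}

\begin{lemma}\label{le:loops}
For $x\in\Lambda\cap B(0,2)$, let $\theta_k(x)=4^{-k}\sum_\pi(1-U_\pi)$, where $\pi$ ranges over the lattice loops with $k$ steps, based at $x$, which stay within distance $n\eps\sqrt k$ of $x$. Outside a negligible event, for all $1\le k\le k_*$,
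\[
|\theta_k(x)|\lesssim\eps^2,\qquad\Big|\int_a(\tr\theta_k-\E\tr\theta_k)\Big|\lesssim\eps^3\sqrt k .
\]
\end{lemma}

\begin{proof}[These lemmas imply Proposition~\ref{pr:comp}]
\emph{Resolvents.} Let $\|u\|+\|Hu\|\le1$ and $\|v\|+\|H'v\|\le1$. Then $\|Du\|^2+\langle u,\cV u\rangle\lesssim1$, so the norm of $u$ on $\{|x|>6-3\tau\}$ is $\tO(\tau^2)$. Let $\chi$ be a smooth cut-off at scale $\tau$, equal to $1$ on $B(0,6-2\tau)$ and to $0$ outside $B(0,6-\tau)$. The field $[\Delta,\chi]u$ is supported in $\{|x|>6-3\tau\}$ and has norm $\tO(\tau^{-1})$, and $\|\Delta\chi u\|\lesssim\tau^{-4}$. The same holds for $v$. Hence $\langle u,H'v\rangle-\langle Hu,v\rangle$ changes by $\tO(\tau)$ if we replace $u,v$ with $\chi u,\chi v$. On the support of $\chi$, the two samplings of $M+\cV$ differ by $\tO(\eps\tau^{-5})$. As $\eta\tau^{-8}\le\tau$, Lemma~\ref{le:forms} gives
\[
|\langle u,H'v\rangle-\langle Hu,v\rangle|+\|u-\Pi_B'u\|+\|v-\Pi_Bv\|\lesssim\tau,
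\]
where $\Pi_B$ is the projection on the fields which vanish outside $\Lambda\cap B$.

Let $s=c_1n$, so that $H+s,H'+s\ge1$. For $u=R_sf$ and $v=R_s'g$,
\[
\langle f,(R_s-R_s')g\rangle=\langle u,H'v\rangle-\langle Hu,v\rangle+\langle u-\Pi'_Bu,g\rangle-\langle f,v-\Pi_Bv\rangle .
\]
Thus $\|R_s-R_s'\|\lesssim\tau$. This implies \eqref{eq:bottom}, since $\|R_s\|=(\lambda_1(H)+s)^{-1}$. If $H,H'\ge0$, the identity $R_\nu-R_\nu'=(1+(s-\nu)R_\nu)(R_s-R_s')(1+(s-\nu)R_\nu')$ gives $\|R_\nu-R_\nu'\|\lesssim\tau$ for all $\nu\ge1$.

\emph{Diagonals.} For $s\ge\nu_*$ we have $z_s^{k_*}\le\exp(-c\nu_*^{1/2})$. A walk with $k$ steps goes farther than $n\eps\sqrt k$ with probability at most $Ce^{-cn^2}$. So \eqref{eq:walk} gives, on $a$,
\begin{equation}\label{eq:Theta}
\Theta_s=\frac14\sum_{k=1}^{k_*}z_s^{k+1}\theta_k+O\Big(\eps^{10}\sum_{k\ge1}z_s^{k+1}\Big).
\end{equation}
By Lemma~\ref{le:loops} and \eqref{eq:sigma}, $|\Theta_s|+|\sigma_s|\lesssim1/s$ on $a$. For $\nu\le s=\nu_*^2$, write
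\[
\sigma_\nu(x)=\sigma_s(x)+(s-\nu)(R_\nu R_s)(x,x)-(g_\eps(\nu)-g_\eps(s)).
\]
We have $\|R_\nu R_s-R'_\nu R'_s\|_{\rm tr}\lesssim\tau$ by Lemma~\ref{le:det}. By duality with multiplication operators, the trace norm controls the $L^1$ norm of the diagonal. Using \eqref{eq:free} for the last term, we get $\|\sigma_\nu-\sigma_\nu'\|_{L^1(a)}\lesssim\nu_*^{-2}+\nu_*^2\tau\lesssim\nu_*^{-2}$. This bound therefore holds for all $\nu\ge1$.

\emph{Determinants.} Let $\nu\ge\nu_*$, and insert \eqref{eq:Theta} in \eqref{eq:D}. We have $\int_0^\infty z_s^{k+1}\d s=4/(\eps^2k)$ and $\sum_{k\le k_*}\eps k^{-1/2}\le2\nu_*^{-1/4}$. By Lemma~\ref{le:loops}, $\cD_\nu$ is within $\tO(\nu_*^{-1/4})$ of the deterministic number
\[
\overline\cD_\nu=\frac14\sum_{k=1}^{k_*}\int_\nu^\infty z_s^{k+1}\d s\int_a\E\tr\theta_k-|a|g_\eps(\nu)\tr c_\eps .
\]
This number does not depend on $r$. Lemma~\ref{le:loops} with $r=1$ gives $|\E\tr\theta_k|\le Cn^C\eps^2$, so that $|\overline\cD_\nu|\le Cn^C$. We set $\omega_\nu=\overline\cD{}'_\nu-\overline\cD_\nu$. For $\nu<\nu_*$ we set $\omega_\nu=\omega_{\nu_*}$, and we integrate $\partial_\nu\cD_\nu=\int_a\tr\sigma_\nu-d_V\partial_\nu g_\eps(\nu)\int_aM$ between $\nu$ and $\nu_*$. This adds an error $\tO(\nu_*^{-1})$ to $\cD'_\nu-\cD_\nu$.

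Since $\nu_*^{-1/4}=2^{-n/1920}$, all the conclusions hold with $\kappa=1/2000$, outside an event of probability at most $e^{-n^r}$, as soon as $n\ge n(r)$. It remains to choose, for each $n$, the largest $r\le n$ such that $n\ge n(r)$.
\end{proof}

We will use the following remark twice.
\begin{quote}
$(*)$ Let $(X_x)$ be indexed by the vertices in a square of side $l\le C$. Let $\eps\le l'\le l$ and $b\ge\eps^2$. Suppose that variables at mutual distances at least $l'$ are independent, that $|X_x|\le\eps^{-C}$, and that $|X_x|\le b$ outside a negligible event. Then, outside a negligible event, the average of the $X_x$ is within $CKbl'/l$ of its mean.
\end{quote}
To prove it, truncate at $b$, split the vertices into $O((l'/\eps)^2)$ classes of independent variables, and apply Hoeffding's inequality in each class.

\subsection{Proof of Lemma~\ref{le:gauge}}
Outside a negligible event, every triangle $t$ with vertices in $(2^{-n}\Z^2\cup\Lambda\cup\Lambda')\cap B(0,7)$ satisfies
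\begin{equation}\label{eq:tri}
d(U_{\partial t},1)\le K|t|^{1/2}.
\end{equation}
Applied to the triangles $0xx'$, this shows that the radial gauge is tame.

Choose $k_0$ with $n^3K\le2^{k_0}<2n^3K$, and let $\varrho=2^{-k_0}$. The disc lies in a block of $3\times3$ plaquettes of $2^{-k_0}\Z^2$. We fix the gauge on $2^{-k}\Z^2$ in this block by induction on $k$, and we call $a_k$ the maximum of $d(U_e,1)$ over its edges. Gauging a spanning tree to $1$ gives $a_{k_0}\le CK2^{-k_0}$.

At level $k$, write $U_e=\exp X_e$ with $|X_e|\le a_k$. Choose the gauge at the midpoint of $e$ so that both halves carry $\exp(X_e/2)$. Consider a plaquette whose bottom, top, left and right sides carry $X_b,X_t,X_l,X_r$. By \eqref{eq:tri}, $|X_b+X_r-X_t-X_l|\le C\rho_k$, where $\rho_k=K2^{-k}+a_k^2$. Define a comparison field $\widetilde U$, equal to $U$ on the sides, to $\exp((X_b+X_t)/4)$ on the two inner horizontal edges, and to $\exp((X_l+X_r)/4)$ on the two inner vertical edges. For both $U$ and $\widetilde U$, the holonomies of the four small plaquettes are within $C\rho_k$ of $1$. Choose the gauge at the centre so that $U=\widetilde U$ on one inner edge. Turning around the centre, we find that they are within $C\rho_k$ of each other on the other three. Hence $a_{k+1}\le a_k/2+C\rho_k$.

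The numbers $b_k=2^ka_k$ thus satisfy $b_{k+1}\le b_k+C(K+2^{-k_0}b_k^2)$. By induction and by the choice of $k_0$, $b_k\le CnK$ for $k\le n$. Finally, for each remaining point $x$ of $\Lambda\cup\Lambda'$, gauge to $1$ the segment from $x$ to a nearest point $\bar x$ of $2^{-n}\Z^2$. If $|x-y|\le2^{4-n}$, the loop made of $[x,\bar x]$, a shortest dyadic path to $\bar y$, $[\bar y,y]$ and $[y,x]$ is a product of a bounded number of triangles of area $O(\eps^2)$. We conclude by \eqref{eq:tri}.\qed

\subsection{Proof of Lemma~\ref{le:forms}}
We use three scales, common to the two lattices:
\[
\ell_0=2^{-5n/6},\qquad\ell=2^{-3n/4},\qquad\ell_1=2^{-n/2}.
\]
Cut $u$ and $v$ with a smooth partition of unity whose supports have diameter $\varrho/8$. This costs a factor $\tO(1)$, so we can assume that both fields are supported in a disc of radius $\varrho/2$. Let $h$ be the gauge transformation given by Lemma~\ref{le:gauge} in the concentric disc of radius $\varrho$. Since the initial gauge is tame, the step functions defined by $h$ on $\Lambda$ and on $\Lambda'$ differ by $\tO(2^{-n/3})$. We can therefore work in the new gauge, in which $A_j(x)=\eps^{-1}\log U_{x,x+\eps e_j}$ satisfies $|A|\lesssim1$.

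\emph{Step 1: a Hodge decomposition.} Let $\chi$ be smooth and radial, equal to $1$ on $B(0,\frac12)$ and supported in $B(0,1)$. Define, on $\R^2$ and on $\Lambda-x_0$ respectively,
\[
\Gamma(x)=\frac{\chi(x/\ell)}{2\pi}\log\frac\ell{|x|},\qquad\Gamma^\Lambda(x)=\chi(x/\ell)\Big(\frac1{2\pi}\log\frac\ell\eps+\frac{\mathfrak k-\mathfrak a(x/\eps)}4\Big),
\]
where $x/\eps$ is read in the basis $(e_1,e_2)$. Then $\varphi=\delta_0+(\partial_1^2+\partial_2^2)\Gamma$ is a fixed smooth function rescaled to the scale $\ell$. Let $\varphi^\Lambda=\eps^{-2}\one_{\{0\}}-\Delta_0\Gamma^\Lambda$. By Lemma~\ref{le:pot} and the discrete Leibniz rule,
\[
|\varphi^\Lambda-\varphi|\le C\eps\ell^{-3},\qquad\|\nabla\Gamma^\Lambda\|_{L^1}\le C\ell,\qquad\|\nabla\nabla\Gamma^\Lambda\|_{L^1}\le Cn,\qquad\|\nabla\Gamma^\Lambda-\partial\Gamma\|_{L^1}\le Cn\eps .
\]
For the first bound, note that second differences of $\mathfrak a$ do not occur, because $\mathfrak a$ is harmonic away from $0$. Furthermore,
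\begin{equation}\label{eq:log}
\|\nabla\Gamma^\Lambda\|^2=\Gamma^\Lambda(0)-\langle\Gamma^\Lambda,\varphi^\Lambda\rangle=\frac1{2\pi}\log\frac\ell\eps+\frac{\mathfrak k}4-\int\Gamma\varphi+O(\eps/\ell).
\end{equation}
With lattice convolutions, set
\[
\bar A=\varphi^\Lambda*A,\quad\alpha=\Gamma^\Lambda*(\nabla_1^*A_1+\nabla_2^*A_2),\quad\psi=\Gamma^\Lambda*(\nabla_1A_2-\nabla_2A_1),\quad b=(-\nabla_2^*\psi,\nabla_1^*\psi).
\]
Then $A=\bar A+\nabla\alpha+b$, with $|\alpha|+|\psi|\lesssim\ell$ and $|\bar A|+|\nabla\alpha|+|b|\lesssim1$.

\emph{Step 2: the two lattices agree at scale $\ell$.} Let $e$ be a vector of the canonical basis of $\R^2$. Fix a staircase $\pi$ in $\Lambda-x_0$ from $0$ to a vertex nearest to $\ell_0e$, and let $\Sigma(x)$ be the signed sum of $\eps A$ along $x+\pi$. Then $U_{x+\pi}=1+\Sigma(x)+\tO(\ell_0^2)$. By Corollary~\ref{co:YM}, outside a negligible event, each $U_{x+\pi}$ is within $\tO(\sqrt{\eps\ell_0})$ of the holonomy of its chord. When the tiles of $x$ and $x'$ overlap, the chords of $x+\pi$ and $x'+\pi'$ are two sides of a quadrilateral made of two triangles of area $O(\eps\ell_0)$. Its other sides have holonomy $1+\tO(\eps)$. By \eqref{eq:tri}, the step functions $\Sigma$ and $\Sigma'$ thus differ by $\tO(\sqrt{\eps\ell_0})=\tO(\eta\ell_0)$. We integrate against a function $f$, move the translations from $A$ to $f$, and divide by $\ell_0$:
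\[
\Big|\int f\,(A-A')\Big|\lesssim\eta\|f\|_{L^1}+\sup_{|y|\le2\ell_0}\|f(\cdot+y)-f\|_{L^1}.
\]
We apply this to translates of $\varphi$ and $\partial\Gamma$. Let $\mathcal A=\varphi*A$, where the convolution is now on $\R^2$. Since $\ell_0/\ell=\eta$, we get
\begin{equation}\label{eq:low}
|\bar A-\mathcal A|+|\bar A'-\mathcal A|\lesssim\eta,\qquad|\psi-\psi'|\lesssim\eta\ell,\qquad|\partial^i\mathcal A|\lesssim\ell^{-i}\quad(i\le2).
\end{equation}

\emph{Step 3: the counterterm.} Cut $\Lambda$ into squares $S$ whose side is comparable to $\ell_1$. We claim that, outside a negligible event,
\begin{equation}\label{eq:square}
\frac1{|S|}\int_S\sum_jb_j^{\mathsf T}b_j=\|\nabla\Gamma^\Lambda\|^2\,\Cas+\tO(2^{-n/4}).
\end{equation}
Enlarge $S$ by $2\ell$ and choose a comb as a spanning tree of the larger square. Let $g_p$ be the holonomy of the plaquette $p$, transported to the root along the comb, and let $\xi_p=(g_p-g_p^{-1})/2$. By Lemma~\ref{le:YM}, the matrices $\xi_p/\eps$ are independent, centred and uniformly sub-Gaussian. Applying the generator of the Brownian motion to the smooth function $g\mapsto\xi^{\mathsf T}\xi$ gives $\E\xi_p^{\mathsf T}\xi_p=\eps^2\Cas+O(\eps^4)$.

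In our gauge, the holonomies along the comb are $1+\tO(\ell_1)$. Labelling a plaquette by its lower left corner, we thus have $\eps^2(\nabla_1A_2-\nabla_2A_1)(p)=\xi_p+\tO(\eps\ell_1)$. Hence
\[
b(x)=\beta(x)+\tO(\ell\ell_1/\eps),\qquad\beta(x)=\sum_p(-\nabla_2^*\Gamma^\Lambda,\nabla_1^*\Gamma^\Lambda)(x-p)\,\xi_p .
\]
The mean of $\sum_j\beta_j^{\mathsf T}\beta_j$ is $\|\nabla\Gamma^\Lambda\|^2\Cas+\tO(\eps^2)$, and $|\beta|\le nK$ outside a negligible event. Now \eqref{eq:square} follows from $(*)$ with $l'=3\ell$.

\emph{Step 4: the quadratic form on one lattice.} For a lattice field $w$,
\begin{equation}\label{eq:cov}
D((1-\alpha)w)=\nabla w+(\bar A+b)w+\tO\big(\ell(|w|+|\nabla w|)\big).
\end{equation}
Let $w,z$ be two fields on $\Lambda$ whose $L^2$ norms, and those of their gradients, are $\tO(1)$. Summation by parts turns $\langle\nabla w,bz\rangle$ into the integral of $\psi$ against $\nabla_1(\nabla_2w\otimes z)-\nabla_2(\nabla_1w\otimes z)$. The terms $\nabla_1\nabla_2w\otimes z$ cancel, and only products of two first differences remain. Thus $\langle\nabla w,bz\rangle=\tO(\ell)$, and
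\begin{equation}\label{eq:form}
\langle D(1-\alpha)w,D(1-\alpha)z\rangle=\langle\nabla w+\bar Aw,\nabla z+\bar Az\rangle+\big(\langle\bar Aw,bz\rangle+\langle bw,\bar Az\rangle\big)+\langle bw,bz\rangle+\tO(\ell).
\end{equation}

\emph{Step 5: conclusion.} Write $u=(1-\alpha)w$ and $v=(1-\alpha')z$, so that $z$ is now a field on $\Lambda'$. By \eqref{eq:cov}, $\|\nabla w\|+\|\nabla'z\|\lesssim1$. Let $J$ be the convolution with a smooth, even, compactly supported probability density at scale $\ell_0$. The measure $\partial_jw$ is obtained by pushing the mass of $\nabla_jw$ in each tile to one of its sides. It follows that
\[
\|Jw-w\|\lesssim\ell_0,\qquad\|\partial Jw-J\nabla w\|\lesssim\eps/\ell_0,\qquad\|\partial^2Jw\|\lesssim1/\ell_0 .
\]
Set $\hat w=\Pi'Jw$ and $\hat z=\Pi Jz$. Since $\Pi'$ commutes with $\nabla'$, we have $\|\nabla'\hat w-J\nabla w\|\lesssim\eps/\ell_0$. Also $\|u-(1-\alpha')\hat w\|\lesssim\ell$, which gives the bound on $u-\Pi'u$. The symmetric statements hold for $z$ and $v$. Therefore
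\[
\langle u,\Delta'v\rangle-\langle\Delta u,v\rangle=\langle D'(1-\alpha')\hat w,D'(1-\alpha')z\rangle-\langle D(1-\alpha)w,D(1-\alpha)\hat z\rangle+\tO(\ell).
\]
We expand both terms by \eqref{eq:form} and compare the three contributions.

By \eqref{eq:low}, $\|[J,\mathcal A]\|\lesssim\eta$, so $\nabla'\hat w+\bar A'\hat w=J(\nabla w+\mathcal Aw)+\tO(\eta)$ in $L^2$, and similarly for $\hat z$. As $J$ is self-adjoint, the first contribution equals $\langle J(\nabla w+\mathcal Aw),\nabla'z+\mathcal Az\rangle+\tO(\eta)$ for both lattices.

In the other two contributions, we replace the fields with $Jw$ and $Jz$, and $\bar A,\bar A'$ with $\mathcal A$, at a cost $\tO(\eta)$. The second contribution becomes $\int\langle f,b\rangle$, respectively $\int\langle f,b'\rangle$, with the same $f$, trilinear in $(\mathcal A,Jw,Jz)$. We have $\|\partial f\|_{L^1}\lesssim1/\ell$ and $\|\partial^2f\|_{L^1}\lesssim1/(\ell\ell_0)$, so that
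\[
\int\langle f,b\rangle=\int\langle\nabla_1f_2-\nabla_2f_1,\psi\rangle=\int\langle\operatorname{curl}f,\psi\rangle+\tO(\eps/\ell_0).
\]
By \eqref{eq:low}, this is the same for both lattices up to $\tO(\eta)$.

Finally, $\|\partial(Jw\otimes Jz)\|_{L^1}\lesssim1$. By \eqref{eq:square} and the Poincar\'e inequality in the squares $S$, the third contribution is $\|\nabla\Gamma^\Lambda\|^2\langle u,\Cas v\rangle+\tO(\eta)$. By \eqref{eq:log}, its values on $\Lambda'$ and on $\Lambda$ differ by $\langle u,(c_{\eps'}-c_\eps)v\rangle+\tO(\eta)$.\qed

\subsection{Proof of Lemma~\ref{le:loops}}
The loops in $\theta_k(x)$ stay in the disc of radius $\varrho$ around $x$. We use the gauge of Lemma~\ref{le:gauge} there, and we replace $U$ with $1$ elsewhere, so that $|U_e-1|\lesssim\eps$ on all edges. For a path $\pi=(x_0,\dots,x_k)$, let $h_i$ be the holonomy of its first $i$ steps, and set
\[
v(y)=\frac14\sum_{y'\sim y}(U_{yy'}-1),\qquad\mathsf M(\pi)=h_k-1-\sum_{i<k}h_iv(x_i).
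\]
The reversed path $\hat\pi$ has partial holonomies $h_k^{-1}h_{k-i}$, whence
\[
2(h_k-1)=\mathsf M(\pi)-h_k\mathsf M(\hat\pi)+v(x_0)-h_kv(x_k).
\]
Under the simple random walk started from $x$, $\mathsf M$ is a martingale with increments $\tO(\eps)$. By Azuma's inequality, $|\mathsf M(\pi)|\lesssim\eps\sqrt k$ except for paths of total probability $Ce^{-n^2}$. Reversal preserves our set of loops, so $|U_\pi-1|\lesssim\eps\sqrt k$ except for loops of total probability $Ce^{-n^2}$. Reversal also gives
\[
\theta_k(x)=\tfrac12\,4^{-k}\sum_\pi(1-U_\pi)^{\mathsf T}(1-U_\pi).
\]
The return probability is at most $C/k$, so $|\theta_k(x)|\lesssim\eps^2$. The second bound follows from Corollary~\ref{co:YM} and from $(*)$ with $l'=Cn\eps\sqrt k$, applied to $\tr\theta_k(x)$ multiplied by the proportion of the tile of $x$ which lies in $a$.\qed

\section{Thermodynamic limit}
\subsection{Reduction to a weak interaction}
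We assume, as we may, that $P(0)=0$. In the torus, choose a maximal $1$-separated set $(x_a)$ which contains $\Z^2\cap B(0,L/4)$. Its closed Voronoi \emph{cells} $a$ are convex polygons with $B(x_a,\frac12)\subset a\subset\overline B(x_a,1)$. Near the origin they are the unit squares centred on $\Z^2$, whatever the lattice. We identify a fixed large neighbourhood of each cell with a planar disc, by lifting $x_a$ to the fundamental domain centred at $0$.

Consider a graph on the torus whose faces are discs and which contains the lattice, the boundaries of the cells, and the finitely many segments on which the events used below depend. By Lemma~\ref{le:YM}, we can replace the product in \eqref{eq:model} with the product over the faces of this graph. Define
\[
\d\Q=\prod_aq_{|a|}(U_{\partial a})^{-1}\prod_fq_{|f|}(U_{\partial f})\d U\otimes\mathcal N(\d\zeta),
\]
where $\mathcal N$ is the standard Gaussian measure on the Euclidean space of lattice fields. Under $\Q$, the edges on the boundaries of the cells are independent and Haar distributed. Conditionally on them, the interiors are independent, and each one depends only on its own boundary. Hence \emph{the variables in two disjoint unions of cells are independent}. In a simply connected union $X$ of cells which lifts to the plane, $U$ has density $\prod_{a\subset X}q_{|a|}(U_{\partial a})^{-1}$ with respect to $\PP$. This density lies between $C^{-\#X}$ and $C^{\#X}$.

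\begin{lemma}\label{le:main}
Let $p\ge2$ and $\delta>0$. There exist $\eps_0$ and $m_0$ such that the following holds for $\eps\le\eps_0$, $m\ge m_0$ and $L\geq C$. The measure $\mu_{\Lambda,L}$ is the image, under a linear change of variables $\phi=T(U)\zeta$, of a probability measure proportional to
\begin{equation}\label{eq:rep}
\prod_aq_{|a|}(U_{\partial a})e^{\Phi_a}\prod_{\text{polymers }X}e^{\Psi_X}\d\Q,
\end{equation}
where the $\Phi_a$ and $\Psi_X$ are gauge-invariant functions of $(U,\zeta)$. Moreover:
\begin{enumerate}[(a)]
\item $\Phi_a$ and $\phi|_a$ depend only on the variables in $B(x_a,22)$, and $\Psi_X$ only on those in $X$.
\item $\|e^{\Phi_a}-1\|_{L^p(\Q)}\le\delta$ and $\sum_{X\cap a\ne\emptyset}e^{13\#X}\|\Psi_X\|_\infty\le\delta$.
\item $\|\Ob_Q(f)\|_{L^k(\Q)}\le Ck^C\|f\|_{L^{3/2}}$ for $k\geq1$ and $f$ supported in a cell.
\item Let $U$ have the law $\PP$ in the radial gauge at $0$, and let $\zeta=\Pi\Xi$ for an independent $V$-valued white noise $\Xi$. Along any sequence with $\eps\to0$ and $L\to\infty$, each $\Phi_a$, each $\Psi_X$ and each observable converges in probability, to a limit which does not depend on the sequence.
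\item For $Q=|\cdot|^2$, the law of the limit of $\Ob_Q(\one_a)$ has no atom.
\end{enumerate}
If we only assume $m\ge m_1$, for some $m_1$ independent of $P$, then \eqref{eq:rep} and (a)--(c) still hold, with the first bound in (b) replaced by $\|e^{\Phi_a}\|_{L^p(\Q)}+\|\Phi_a\|_{L^1(\Q)}\le C$.
\end{lemma}

We postpone the proof, and first deduce the results of the introduction. We write $\langle\cdot\rangle$ for the expectation under \eqref{eq:rep}. Let $X_a$ be the union of the cells which meet $B(x_a,22)$. There is an absolute even integer $p$ such that the cells can be split into $p/2$ classes, within each of which the $X_a$ are disjoint. We use the lemma with this $p$. If each $F_a$ depends only on $X_a$, H\"older's inequality and independence give
\begin{equation}\label{eq:holder}
\Big\|\prod_aF_a\Big\|_{L^2(\Q)}\le\prod_a\|F_a\|_{L^p(\Q)}.
\end{equation}

\begin{proof}[Lemma~\ref{le:main} implies Theorem~\ref{th:gap}]
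Let $\delta$ be a small absolute constant. Dividing all lengths by $s$ replaces $q_t$ with $q_{s^2t}$, $m$ with $sm$, and $P$ with $s^2P$ plus an invariant quadratic form which does not depend on $\eps$ or $m$. The model keeps its form, so we can assume that $\|q_t-1\|_\infty\le\delta$ for $t\ge\pi/4$. In these units, we prove the theorem with $\gamma=1$.

Write the density in \eqref{eq:rep} as $\prod_i(1+f_i)$, where $i$ is a cell or a polymer, with support $X_i$. For a set $I$ of indices, let $f_I=\prod_{i\in I}f_i$ and $X_I=\bigcup_{i\in I}X_i$. By (b) and \eqref{eq:holder}, $\|f_I\|_{L^2(\Q)}\le\delta_I=\prod_{i\in I}\delta_i$, where $\delta_a=3\delta$ and $\delta_X=2\|\Psi_X\|_\infty$. For $\delta$ small, $\sum_{i:X_i\cap a\ne\emptyset}\delta_ie^{13\#X_i}\le1$ for all $a$. We claim that
\begin{equation}\label{eq:tree}
\sum_{I:\ X_I\text{ connected},\ X_I\cap a\ne\emptyset}\delta_Ie^{12\#X_I}\le1 .
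\end{equation}
This is proved by induction on the maximal cardinality allowed for $I$. Remove from $I$ an index $i$ whose support meets $a$. Each remaining component meets a cell of $X_i$, so by induction the sum over these components is at most $e^{\#X_i}$, and the claim follows.

Lemma~\ref{le:KP} thus applies to the weights $w(Y)=\sum_{I:X_I=Y}\Q[f_I]$. Let $F$ depend on the variables $(U,\zeta)$ in a union of cells $X$. Expanding the product and using independence, we get
\begin{equation}\label{eq:expansion}
\langle F\rangle=\sum_I\Q[Ff_I]\exp\Big(-\sum_{\mathcal C\text{ meets }X\cup X_I}w^T(\mathcal C)\Big),
\end{equation}
where the sum is over the sets $I$ such that every component of $X_I$ meets $X$. The exponential is at most $e^{\#X+\#X_I}$, and $\sum_I\delta_Ie^{12\#X_I}\le e^{\#X}$ by \eqref{eq:tree}. So the terms with $\#X_I\ge j$ contribute at most $e^{2\#X-11j}\|F\|_{L^2(\Q)}$. In particular,
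\begin{equation}\label{eq:ac}
|\langle F\rangle|\le e^{2\#X}\|F\|_{L^2(\Q)}.
\end{equation}

Let $F'$ depend on $X'$, at distance $d>0$ from $X$. In the expansions of $\langle FF'\rangle$ and of $\langle F\rangle\langle F'\rangle$, discard the terms whose total size is at least $d/10$. Cells have diameter at most $2$, so the remaining terms are indexed, in both expansions, by the same pairs $(I,I')$, and $X\cup X_I$ is at distance at least $4d/5$ from $X'\cup X_{I'}$. For such a pair, $\Q[FF'f_If_{I'}]=\Q[Ff_I]\Q[F'f_{I'}]$. The two exponents differ by the clusters which meet both sets. These have size at least $2d/5$, hence total weight at most $(\#X+\#X_I)e^{-4d}$. Altogether,
\begin{equation}\label{eq:decay}
|\langle FF'\rangle-\langle F\rangle\langle F'\rangle|\le e^{C(\#X+\#X')}\|F\|_{L^4(\Q)}\|F'\|_{L^4(\Q)}e^{-d}.
\end{equation}
By (a), a function of $(U,\phi)$ in a set is a function of $(U,\zeta)$ in a bounded neighbourhood of this set. The theorem follows.
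\end{proof}

\begin{proof}[Lemma~\ref{le:main} implies Theorem~\ref{th:limit} and Corollary~\ref{co:W}]
We keep the same units. Let $F$ be a continuous function, with polynomial growth, of finitely many observables. By (c), $\|F\|_{L^4(\Q)}$ is bounded. The tails of both sums in \eqref{eq:expansion} are therefore small, uniformly in $\Lambda$ and $L$. What remains is a continuous function of finitely many numbers $\Q[Ff_I]$ and $\Q[f_I]$. For $L$ large, each of them is an expectation under $\PP$ with a fixed bounded density. It converges by (d), since the integrand is bounded in $L^{4/3}$. Hence $\langle F\rangle$ converges, to a limit which does not depend on the lattices.

An isometry maps lattices to lattices and staircases to staircases, and it carries the measures \eqref{eq:model} along. This gives the invariance. For reflection positivity, take $\Lambda=\eps\Z^2$ and $L/\eps$ even. Conditionally on the variables on two opposite lattice lines, the two halves of the torus are independent, and their laws are mirror images of each other. The lattice measure is thus reflection positive, and so is the limit. This proves (i). Property (ii) follows from (c), from \eqref{eq:ac} applied to $|\Ob_Q(f\one_a)|^k$, and from Minkowski's inequality. Property (iii) follows from (c) and \eqref{eq:decay}.

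The bound \eqref{eq:ac} passes to the limit for bounded continuous functions of the observables. Their law under $\mu$ is thus absolutely continuous with respect to the law of their limits in (d). This gives the claim on Wilson loops. With (e), it also shows that $\int_a\wick{|\phi|^2}$ has a positive variance under $\mu$. Cut $a$ into $j^2$ equal squares. By \eqref{eq:moments}, the pairs of squares which touch contribute $O(j^2j^{-8/3})$ to this variance. For $j$ large, two squares at a positive distance must therefore be correlated, which proves (iv).

By \eqref{eq:moments} and H\"older's inequality, the moments extend to Schwartz functions and satisfy the assumptions of Lemma~\ref{le:OS}. Polynomials in the fields, with test functions compactly supported at positive times, give a dense set of vectors in the Hilbert space. By (iii), the component of such a vector orthogonal to the vacuum has a spectral measure whose Laplace transform is $O(e^{-\gamma t})$. This measure is thus supported in $[\gamma,\infty)$. By (i) and (iv), the Hilbert space is not reduced to the vacuum.
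\end{proof}

\begin{proof}[Lemma~\ref{le:main} implies Theorem~\ref{th:all}]
We do not rescale, and we take all the cells to be unit squares. Their sides lie on lattice lines, so Lemma~\ref{le:chess} applies. We use the last statement of Lemma~\ref{le:main}. By Jensen's inequality, the total mass of \eqref{eq:rep} is at least $e^{-CL^2}$. By \eqref{eq:holder}, the $L^2(\Q)$ norm of its density is at most $e^{CL^2}$. Let $F=|\Ob_Q(f)|^k$, with $f$ supported in a cell. Using \eqref{eq:holder} once more, and then (c),
\[
\langle F\rangle\le\Big\langle\prod_aF_a\Big\rangle^{1/L^2}\le C\max_a\|F_a\|_{L^p(\Q)}\le\big(Ck^C\|f\|_{L^{3/2}}\big)^k .
\]
This gives \eqref{eq:moments}, and a diagonal extraction gives the limit points. They inherit reflection positivity and invariance under dyadic translations. Invariance under all translations follows by continuity, from \eqref{eq:moments}.
\end{proof}

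\subsection{A square root with finite range}
Let $j=\lfloor1/(2\eps)\rfloor$. For $\lambda=16\eps^{-2}\sin^2\vartheta$, set
\[
\mathsf p(\lambda)=\Big(\frac{\sin j\vartheta}{j\sin\vartheta}\Big)^4=\prod_{i=1}^{j-1}\Big(1-\frac{\eps^2\lambda}{16\sin^2(i\pi/j)}\Big)^2 .
\]
This is a polynomial of degree at most $1/\eps$. On $\mathcal I=[0,16\eps^{-2}]$, it satisfies $0\le\mathsf p\le\min(1,C\lambda^{-2})$. The first factor of the product shows that $1/\mathsf p(-\nu)\le(C_0/\nu)^2$ for $\nu>0$, with $C_0$ an absolute constant. We put $\delta_m=(C_0/m^2)^2$, and assume that $m\ge1$ and $\delta_m\le1/4$. The function
\[
\mathsf r_\nu(\lambda)=\frac{1-\mathsf p(\lambda)/\mathsf p(-\nu)}{\lambda+\nu}
\]
is a polynomial too. For $\lambda\in\mathcal I$ and $i\ge1$, define
\[
\mathsf t=\frac2\pi\int_0^\infty\mathsf r_{m^2+s^2}\d s,\quad\mathsf k=1-(\lambda+m^2)\mathsf t^2,\quad\mathsf h=\int_{m^2}^\infty\frac{\mathsf p(\lambda)\d\nu}{(\lambda+\nu)\mathsf p(-\nu)},\quad\mathsf h_i=\int_{m^2}^\infty\frac{\mathsf r_\nu\d\nu}{\mathsf p(-\nu)^i}.
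\]
A pointwise limit of polynomials of bounded degree is a polynomial. So $\mathsf t$, $\mathsf k$, $\mathsf h_i$ and
\[
\mathsf l=\log(\lambda+m^2)+\mathsf h=\log m^2+\int_{m^2}^\infty(\nu^{-1}-\mathsf r_\nu)\d\nu
\]
are polynomials of degree at most $2/\eps$. We have $\mathsf t=(\lambda+m^2)^{-1/2}(1-\mathsf p\,\mathsf s)$, where $\mathsf s(\lambda)$ is the average of $1/\mathsf p(-m^2-s^2)$ under the probability measure $\frac2\pi\frac{(\lambda+m^2)^{1/2}}{\lambda+m^2+s^2}\d s$ on $\R_+$. Thus, on $\mathcal I$,
\begin{equation}\label{eq:poly}
\tfrac12\le(\lambda+m^2)^{1/2}\,\mathsf t\le1,\qquad0\le\mathsf k\le2\delta_m\mathsf p,\qquad0\le\mathsf h\le\delta_m\mathsf p,\qquad0\le\mathsf h_i\le\delta_m^i .
\end{equation}
Summing a geometric series gives $\mathsf h=\sum_{i\ge1}\mathsf p^i\mathsf h_i$. Since $2\log\mathsf t=\log(1-\mathsf k)+\mathsf h-\mathsf l$, we get
\begin{equation}\label{eq:logt}
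2\log\mathsf t=-\mathsf l+\sum_{i\ge1}\big(\mathsf p^i\mathsf h_i-\mathsf k^i/i\big).
\end{equation}

From now on, $\kappa>0$ may decrease from line to line.

\begin{lemma}\label{le:poly}
In the situation of \eqref{eq:comp}, let $\mathsf f$ be one of $\mathsf p,\mathsf t,\mathsf k,\mathsf h,\mathsf h_i$, and let $\mathsf f'$ be its analogue for $\eps'$. Then $\|\mathsf f(H)-\mathsf f'(H')\|\le C2^{-\kappa n}$, uniformly in $m$. For $\mathsf p$, $\mathsf k$ and $\mathsf h$, this also holds in trace norm.
\end{lemma}
\begin{proof}
For $n$ large, the spectrum of $H$ lies in $\mathcal I$. Let $\mathsf p_0(\lambda)=(8\sin(\sqrt\lambda/8)/\sqrt\lambda)^4$, and define $\mathsf f_0$ from $\mathsf p_0$ by the formulas above. For real $|\lambda|\le1/\eps$, we have $j\vartheta=(1+O(\eps))\sqrt\lambda/8$. With the quadratic decay for larger $|\lambda|$, this gives $|\mathsf p-\mathsf p_0|\le C\eps^{1/2}$ on $\mathcal I$ and $|1/\mathsf p-1/\mathsf p_0|\le C\eps^{1/2}$ on $\R_-$. Hence $|\mathsf f-\mathsf f_0|\le C\eps^{1/4}$ on $\mathcal I$.

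On $\R_+$, $\mathsf f_0$ is $C$-Lipschitz and bounded by $C(1+\lambda)^{-1/2}$. It is therefore a $\frac15$-H\"older function of $(1+\lambda)^{-1}\in[0,1]$ which vanishes at $0$. The first claim follows from Lemma~\ref{le:AP} and \eqref{eq:comp}. For the second one, we have $0\le\mathsf f\le C(1+\lambda)^{-2}$, so $\Tr\mathsf f(H)^{1/2}\le Cn^2$ by Lemma~\ref{le:det}. For non-negative operators $F,F'$, it remains to use
\[
\|F-F'\|_{\rm tr}\le(\Tr F^{1/2}+\Tr F'^{1/2})\|F^{1/2}-F'^{1/2}\|\le(\Tr F^{1/2}+\Tr F'^{1/2})\|F-F'\|^{1/2}.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{le:main}}
Let $n_0$ be a large integer, and let $\Lambda$ have order $n>n_0$. In the planar neighbourhood of a cell $a$, set $\Lambda_k=2^{-k}\Z^2$ for $n_0\le k<n$, and $\Lambda_n=\Lambda$. The lattices $\Lambda_{k-1}$ and $\Lambda_k$ both have order $k$. We apply Proposition~\ref{pr:comp} to them, with $x_a$ as the origin and $\nu=m^2$. This defines an event $\mathcal G_{a,k}$ and a number $\omega_{a,k}$.

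\emph{Step 1: the local mass.} Let $N_a$ be the smallest $k\in[n_0,n]$ such that $\mathcal G_{a,j}$ holds for all $k<j\le n$. Set
\[
M(x)=c_1\sum_aN_a\min\big(1,(8-|x-x_a|)_+\big),\qquad N_a^*=\max\{N_b:|x_b-x_a|<15\}.
\]
At most $17^2$ terms of the sum are non-zero at a given point. On $B(x_a,7)$, $M$ is thus admissible at every order $k\ge N_a^*$, and $M\ge c_1N_a$. For every $r$,
\begin{equation}\label{eq:tail}
\PP(N_a^*>k)\le C_re^{-k^r}\qquad(k\ge n_0).
\end{equation}
Let $H^a_k$ be the local operator of Section~\ref{sec:uv}, centred at $x_a$, for the lattice $\Lambda_k$ and the mass $M$. Let $\widehat H_k\le H_k^a$ be the same operator with the constant mass $c_1N_a$. For $k=N_a$, we have $\widehat H_k\ge\Delta+\cV+n_0$, whatever $U$ is. For larger $k$, we apply \eqref{eq:bottom} and \eqref{eq:comp} repeatedly, together with Lemma~\ref{le:det} and $|\Tr R^2-\Tr R'^2|\le(\Tr R+\Tr R')\|R-R'\|$. If $n_0$ is large, we obtain for $\widehat H_k$, and hence for $H_k^a$, the \emph{deterministic} bounds
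\begin{equation}\label{eq:pos}
H_k^a\ge n_0-1,\qquad\Tr(H_k^a+1)^{-2}\le C\qquad(N_a\le k\le n).
\end{equation}

Let $\mathbf H=\Delta-c_\eps+M$ on the whole torus, and $H^a=H^a_n$. Choose uniformly Lipschitz functions $\chi_a$ supported in $B(x_a,2)$ with $\sum\chi_a^2=1$. Expanding the squares gives $\sum_a\|D\chi_au\|^2\le\|Du\|^2+C\|u\|^2$. So $\mathbf H\ge n_0-1-C\ge0$, and the spectrum of $\mathbf H$ lies in $\mathcal I$. Each multiplication by $\mathbf H$ enlarges a support by one lattice step, and $\cV=0$ on $B(x_a,5)$. Therefore
\begin{equation}\label{eq:local}
\mathsf f(\mathbf H)\one_a=\mathsf f(H^a)\one_a\quad\text{for every polynomial $\mathsf f$ of degree at most $2/\eps$.}
\end{equation}

\emph{Step 2: the change of variables.} Let $T=\mathsf t(\mathbf H)$, which is invertible, and $\phi=T\zeta$. Then
\[
S=\frac12\|\zeta\|^2-\frac12\langle\zeta,\mathsf k(\mathbf H)\zeta\rangle+\int\Big(\wick P(\phi)-\frac M2\wick{|\phi|^2}\Big)-\frac{d_V}2g_\eps(m^2)\int M .
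\]
We compute the Jacobian $\det T$ by \eqref{eq:logt}. By \eqref{eq:local},
\[
\Tr\mathsf l(\mathbf H)=\sum_a\Tr\big[\one_a\big(\log(H^a+m^2)+\mathsf h(H^a)\big)\big].
\]
Let $\cD^a_k$ be the quantity $\cD_{m^2}$ associated with $H^a_k$. Up to a deterministic factor, we obtain \eqref{eq:rep} with
\begin{align*}
\Phi_a&=-W_n-\frac12\Tr[\one_a\mathsf h(H^a)]+\frac12\langle\zeta,\mathsf k(H^a)\one_a\zeta\rangle,\\
W_n&=\frac12\Big(\cD_n^a-\sum_{n_0<j\le n}\omega_{a,j}\Big)+\int_a\Big(\wick P(\phi)-\frac M2\wick{|\phi|^2}\Big),\\
\sum_X\Psi_X&=\frac12\sum_{i\ge1}\Tr\big[\mathsf p(\mathbf H)^i\mathsf h_i(\mathbf H)-\mathsf k(\mathbf H)^i/i\big].
\end{align*}
To define the $\Psi_X$, we insert $\sum_b\one_b$ after each factor in the last line and use \eqref{eq:local}. The terms of order $i$ are then indexed by sequences of at most $i+1$ cells, in which consecutive centres are at distance at most $5$. We let $\Psi_X$ be the sum of the terms for which the union of the corresponding sets $X_b$ is $X$. Property (a) now holds by construction.

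By \eqref{eq:pos}, $\|\mathsf p(H^a)\|_{\rm tr}\le C$. By \eqref{eq:poly}, each term of order $i$ is then at most $C(2\delta_m)^i$ in absolute value. Its support has at most $Ci$ cells, and at most $C^i$ such terms meet a given cell. This gives the second bound in (b) for $m$ large, independently of $P$. Likewise, the trace norms of $\mathsf h(H^a)$ and $\mathsf k(H^a)$ are at most $C\delta_m$. By Gaussian integration,
\begin{equation}\label{eq:quad}
\|e^{\Phi_a+W_n}-1\|_{L^{2p}(\Q)}+\|\Phi_a+W_n\|_{L^1(\Q)}\le C\delta_m
\end{equation}
for $m$ large, again independently of $P$.

\emph{Step 3: Wick polynomials.} To estimate $W_n$ and the observables, we can replace $\Q$ with $\PP$, at the cost of a constant. By gauge invariance, we can use the radial gauge at $x_a$ and take $\zeta=\Pi\Xi$. For $N_a^*\le k\le n$, let $T_k=\mathsf t(H_k^a)$, with the polynomial associated with the mesh of $\Lambda_k$, and let $\phi_k=T_k\Xi$. Then $\phi_n=\phi$ on $a$. Define $W_k$, and $\Ob_k(f)$ for $f$ supported in $a$, as $W_n$ and $\Ob_Q(f)$, but with $\Lambda_k$ and $\phi_k$ in place of $\Lambda$ and $\phi$. We claim that, for fixed $U$ and uniformly in $m$,
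\begin{equation}\label{eq:incr}
\|\Ob_k(f)\|_{L^2(\Xi)}\le Ck^C\|f\|_{L^1},\qquad\|\Ob_k(f)-\Ob_{k-1}(f)\|_{L^2(\Xi)}\le C2^{-\kappa k}\|f\|_{L^{3/2}},
\end{equation}
where the second bound is for $k>N_a^*$.

The covariance matrix of $\phi_k(x)$ is the Wick constant of $\Lambda_k$ plus
\[
\hat\sigma_k(x)=\sigma_{m^2}(x)-(\mathsf k(H_k^a)R_{m^2})(x,x).
\]
The component of $\wick Q(\phi_k(x))$ in the $j$-th chaos is therefore that of $\phi_k(x)^{\otimes j}$, contracted with a symmetric tensor $Q_j(\hat\sigma_k(x))$ which is a fixed polynomial in $\hat\sigma_k(x)$. By Wick's formula,
\[
\E_\Xi[\Ob_k(f)\Ob_l(f)]=\sum_jj!\iint f(x)f(y)\big\langle Q_j(\hat\sigma_k(x)),(T_kT_l)(x,y)^{\otimes j}Q_j(\hat\sigma_l(y))\big\rangle\d x\d y .
\]
Consider the indices $k-1$ and $k$. Since $T_k^2\le R_{m^2}$, Lemma~\ref{le:det} and the Cauchy--Schwarz inequality bound all the kernels, as well as $\hat\sigma$, by $Ck^2$. This gives the first bound in \eqref{eq:incr}. By \eqref{eq:comp} and Lemma~\ref{le:poly}, $\|\hat\sigma_k-\hat\sigma_{k-1}\|_{L^1(a)}\le C2^{-\kappa k}$. The Hilbert--Schmidt norms of $T_{k-1}$ and $T_k$ are at most $Ck$, so the four kernels differ from each other by at most $Ck\|T_k-T_{k-1}\|\le C2^{-\kappa k}$ in $L^2$. This proves the second bound with $\|f\|_\infty$ in place of $\|f\|_{L^{3/2}}$. Interpolation with the first bound gives \eqref{eq:incr}.

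By telescoping from $k=N_a^*$, $\|\Ob_n(f)\|_{L^2(\Xi)}\le C(N_a^*)^C\|f\|_{L^{3/2}}$. Lemma~\ref{le:hyper} and \eqref{eq:tail} then give (c).

\emph{Step 4: integrability and smallness.} In this step, the constants depend neither on $n_0$ nor on $m$, unless otherwise stated. On the event $\{N_a^*\le k\}$, we have
\begin{equation}\label{eq:nelson}
W_k\ge1-C_2k^{C_2},\qquad\|W_n-W_k\|_{L^2(\Xi)}\le C2^{-\kappa k},
\end{equation}
for some constant $C_2$. The first bound follows from Lemma~\ref{le:det}, from $|\omega_{a,j}|\le Cj^C$, and from the assumption on $P$, since $M$ and the Wick constant are $O(k)$. The second one follows from \eqref{eq:comp} and \eqref{eq:incr}, since the samplings of $M$ on $\Lambda_{j-1}$ and $\Lambda_j$ differ by $O(j2^{-j})$.

Fix $0<\delta'<1$, and let $\pi_k$ be the probability that $N_a^*>k$ or $|W_n-W_k|>\delta'$. We set $\pi_k=0$ for $k\ge n$. By \eqref{eq:tail}, \eqref{eq:nelson} and Lemma~\ref{le:hyper}, $\pi_k\le C_{r,\delta'}e^{-k^r}$ for every $r$. Moreover, $\PP(W_n<-C_2k^{C_2})\le\pi_k$ for all $k\ge n_0$. Splitting according to the value of $W_n$, we obtain
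\begin{multline}\label{eq:small}
\E|e^{-W_n}-1|^{2p}\le(e^{2\delta'}-1)^{2p}+2\sum_{k\ge n_0}e^{2pC_2(k+1)^{C_2}}\pi_k\\
+e^{2pC_2n_0^{C_2}}\,\PP\big(N_a^*=n_0,\ |W_{n_0}|>\delta'\big).
\end{multline}
We choose $\delta'$ so that the first term is small, and then $n_0$ so that the second one is small. Now let $m\to\infty$. On the fixed lattice $\Lambda_{n_0}$, the Wick constant and the variance of each component of $\phi_{n_0}(x)$ are at most $4^{n_0}/m^2$, and $\cD^a_{n_0}\to0$ by Lemma~\ref{le:det}. So the last term tends to $0$, uniformly in $\Lambda$, $L$ and $a$. With \eqref{eq:quad}, this completes the proof of (b).

If we keep $m$ and $n_0$ fixed, the right-hand side of \eqref{eq:small} is still bounded uniformly in $\Lambda$ and $L$. Also, $\E|W_n|\le C\,\E[(N_a^*)^C4^{N_a^*}]$ by Lemma~\ref{le:det}, \eqref{eq:incr} and \eqref{eq:nelson}, and this is bounded by \eqref{eq:tail}. This proves the last statement of the lemma.

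\emph{Step 5: convergence.} Fix finitely many cells in the plane. Define $N_b^\infty$ as $N_b$, but with the whole sequence of dyadic lattices. It is almost surely finite. With probability tending to $1$ as $\eps\to0$, the events $\mathcal G_{b,n}$ hold and $N_b=N_b^\infty$ for all the cells $b$ involved, so that $M$ does not depend on $\Lambda$.

The triangles $0xx'$ which decide whether the radial gauge at $0$ is tame near these cells, at order $k$, have area $O(2^{-k})$. Almost surely, this gauge is thus tame for all but finitely many pairs of consecutive dyadic lattices. It is tame for $(\Lambda_{n-1},\Lambda)$ with probability tending to $1$. We can therefore apply \eqref{eq:comp}, Lemma~\ref{le:poly} and \eqref{eq:incr} in this single gauge. They show that, along the dyadic lattices, the operators $\mathsf f(H_k^a)$ and the variables $W_k$ and $\Ob_k(f)$ form Cauchy sequences, in the norms given there. They also show that the corresponding objects for $\Lambda$ are within $C2^{-\kappa n}$ of those for $\Lambda_{n-1}$.

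It follows that each term of $\Psi_X$ converges, and the series is dominated by Step 2. The operator $\mathsf k(H^a)\one_a\Pi$ converges in trace norm, because $\Pi\to1$ strongly, so its quadratic form in $\Xi$ converges in probability. Finally, by Corollary~\ref{co:YM}, the holonomy of a staircase is close to that of its chord. In the radial gauge, the latter differs from the holonomy of the limiting segment by a bounded number of triangles of area $O(\eps)$. Hence the Wilson loops converge, and (d) is proved.

\emph{Step 6: the field does not vanish.} Let $T_\infty$ be the limit of $T_k$ along the dyadic lattices. Conditionally on $U$, the limit in (e) is a constant plus an element of the second chaos with kernel $T_\infty\one_aT_\infty$. Such a variable has no atom unless its kernel vanishes, so it suffices to show that $\one_aT_\infty\ne0$ almost surely.

By the Borel--Cantelli lemma, the conclusion of Lemma~\ref{le:gauge} with $r=1$ holds around $x_a$ for $2^{-k}\Z^2$, for all large $k$. A bump function in that gauge gives a unit vector $u_k$, supported in $a$, with $\langle u_k,H_k^au_k\rangle\le k^C$. By \eqref{eq:poly} and Jensen's inequality, $\langle u_k,T_ku_k\rangle\ge\frac12(k^C+m^2)^{-1/2}$. Since $\|T_k-T_\infty\|\le C2^{-\kappa k}$ for large $k$, we get $\langle u_k,T_\infty u_k\rangle>0$ for large $k$. This proves (e).\qed

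\end{document}
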